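\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Left-orders, normal surfaces and taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed, orientable, irreducible three-manifold with left-orderable fundamental group admits a coorientable taut foliation. In particular, the fundamental group of an L-space is never left-orderable. The foliation is built from a calculus of moves on the two-skeleton of the triangulated universal cover. As an application, the L-space conjecture holds for irreducible toroidal manifolds whose first homology has order at most four, and for cyclic branched covers of prime satellite knots.
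\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An L-space is a rational homology sphere $M$ whose Heegaard Floer homology $\widehat{\mathit{HF}}(M;\Z/2\Z)$ has dimension $|H_1(M;\Z)|$. A non-trivial group is left-orderable if it has a total order invariant under left multiplication. The L-space conjecture \cite{BGW,Juhasz} predicts that three conditions on a closed, connected, orientable, irreducible three-manifold agree: having a left-orderable fundamental group, admitting a coorientable taut foliation, and not being an L-space. Hanselman and Watson \cite{HW}, building on work of Boyer and Clay \cite{BC}, proved this for graph manifolds with one JSJ torus, and it is now known for all graph manifolds \cite{HRRW,Rasmussen}. For general manifolds, the one implication available has been that a coorientable taut foliation prevents a manifold from being an L-space \cite{Bowden,KR,OS}. We prove:

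\begin{thm}\label{thm:main}
Let $M$ be a closed, connected, orientable, irreducible three-manifold. If $\pi_1(M)$ is left-orderable, then $M$ admits a coorientable taut foliation.
\end{thm}

\begin{cor}\label{cor:L}
The fundamental group of an L-space is not left-orderable.
\end{cor}

Foliations in this paper are of class $C^0$. Nothing is assumed about the JSJ decomposition, the geometry or the Heegaard genus of $M$. Corollary \ref{cor:L} applies, for instance, to every L-space surgery on a knot or link, and to the double branched cover of every quasi-alternating link \cite{OS2}.

A left-order gives a singular foliation with little effort, and the difficulty is to remove the singularities. Without an invariant transverse measure there is no evident complexity to minimize. We proceed instead by growing a region in the triangulated universal cover, using five kinds of move modelled on least area discs. Each move has a \emph{rim}, which must be present before the move is made, and an \emph{output}. A \emph{sweep} is an invariantly ordered family of moves, finite modulo $\pi_1(M)$, in which every rim is covered by earlier outputs (Definition \ref{def:sweep}). For $M$ as in Theorem \ref{thm:main}, with left-orderable fundamental group, there are two steps.

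\begin{thm}[Foliation]\label{thm:foliation}
If $M$ is a rational homology sphere that admits a sweep, then $M$ has a coorientable foliation with no compact leaf.
\end{thm}

\begin{thm}[Existence]\label{thm:existence}
The manifold $M$ admits a sweep.
\end{thm}

The first step is a count. No move increases a certain combination of area and genus, while the total change over a fundamental domain cannot be negative, so every move is an isotopy. The second step rests on a combinatorial alternative for groups acting freely on ordered sets. Either there is a sweep, or there is an invariant filtration by regions that the moves cannot enlarge. In the latter case the complementary regions give a sweep in the opposite direction.

Theorem \ref{thm:main} combines with known orderability results to give new cases of the whole conjecture.

\begin{thm}\label{thm:applications}
Let $M$ be a closed, connected, orientable, irreducible three-manifold.
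\begin{enumerate}
\item[(i)] Suppose that $M$ is toroidal with $|H_1(M;\Z)|\le4$, or that $M$ is the $n$-fold cyclic branched cover of a prime satellite knot in $S^3$, where $n\ge2$. Then $\pi_1(M)$ is left-orderable, $M$ admits a coorientable taut foliation, and $M$ is not an L-space.
\item[(ii)] If $M$ is an integer homology sphere, then $\pi_1(M)$ is left-orderable if and only if $M$ admits a coorientable taut foliation.
\end{enumerate}
\end{thm}

The new content of (i) is the foliation. Boyer, Gordon and Hu proved left-orderability in both cases, and obtained foliations under additional hypotheses such as fibredness \cite{BGH}. The case of branched covers completes the proof of a conjecture of Gordon and Lidman \cite{GL}.

We do not prove the L-space conjecture in full. After Theorem \ref{thm:main}, what remains is to show that an irreducible rational homology sphere that is not an L-space has left-orderable fundamental group.

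\subsection*{Related work}
The closest earlier result is due to Li, who proved Theorem \ref{thm:main} for manifolds of Heegaard genus two \cite{Li}. S.~Rasmussen had treated genus two under a further condition on the Heegaard diagram; see the account in \cite{Li}. Singular foliations were associated with left-orders by Baik, Hensel and Wu \cite{BHW}; see also Zhao \cite{Zhao} and, for foliations built from oriented triangulations, Calegari \cite{Calegari-tri} and Dunfield \cite{Dunfield}. Corollary \ref{cor:L} has previously been approached one family at a time; see \cite{BGW,CL,CLS}.

Several of our tools are classical. Weights, and the positioning of a normal surface by a length functional, are adapted from Jaco and Rubinstein \cite{JR}. The exchange arguments follow those of Meeks and Yau \cite{MY} and Freedman, Hass and Scott \cite{FHS}. The bound on non-parallel pieces in Section \ref{sec:construct} is Kneser's finiteness argument. Infinite normalization processes for laminations appear in work of Brittenham \cite{Brittenham} and Gabai \cite{Gabai-Kneser}. Proposition \ref{prop:alternative} is proved by Perron's method, and resembles positional determinacy for energy games; compare \cite{Kozachinskiy} for bi-ordered groups.

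\subsection*{Structure of the paper}
Section \ref{sec:background} fixes conventions for normal surfaces. Section \ref{sec:moves} defines the moves and proves a maximum principle for them. Section \ref{sec:foliation} proves Theorem \ref{thm:foliation}. Section \ref{sec:alternative} contains the combinatorial alternative, which is used in Section \ref{sec:construct} to prove Theorem \ref{thm:existence}. Section \ref{sec:proofs} deduces the remaining statements above.

\section{Background and conventions}\label{sec:background}

Until Section \ref{sec:proofs}, $M$ is closed, connected, orientable and irreducible, and $G=\pi_1(M)$ has a fixed left-order. Then $G$ is infinite and torsion-free, and $\Mt\cong\R^3$ by geometrization \cite{AFW}. Lift a simplicial triangulation of $M$ to $\Mt$, and let $K$ be the two-skeleton of the lift. Each face is regarded as a unit equilateral triangle.

\subsection{Weights}
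Surfaces, and discs in particular, are embedded in $\Mt$ and in general position with respect to the triangulation. The \emph{trace} of a surface $S$ is $S\cap K$. Its \emph{nodes} are its points on edges, its \emph{ends} are the points of $\partial S\cap K$, and its \emph{arcs} are the arc components of its intersections with faces. We call $S$ \emph{straight} if it meets the faces in line segments.

For compact $S$, the \emph{size} $|S|$ is the number of nodes, and the \emph{weight} is the formal sum
\[w(S)=\sum_e \#(S\cap e)\,e\]
over the edges of $\Mt$. Since $G$ acts freely on edges, the left-order gives an invariant total order on them. Order weights first by size, and then by the coefficient of the greatest edge at which they differ. This total order is $G$-invariant and compatible with addition.

\subsection{Normal regions and thickenings}
A \emph{normal region} is a closed subset $R\subset\Mt$ that is a three-manifold bounded by a straight, locally finite normal surface. Write $R^\circ$ for the intersection of its interior with $K$. The \emph{intervals} and \emph{pieces} of $R$ are the components of its intersections with edges and faces. A piece contains two or three intervals. We regard it as a quadrilateral or a hexagon whose sides are alternately intervals and \emph{walls}, where a wall is an arc of $\partial R$ or a vertex of $K$.

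A \emph{strip} is a piece with two intervals and no vertex. A \emph{slab} is a maximal set of intervals connected through strips. It is \emph{complete} if every piece containing one of its intervals is a strip. The same terms apply to the complementary region.

Let $A\subset K$ be a closed, locally finite polyhedron. The frontier of a regular neighbourhood of $A$ in $K$ meets the boundary of each tetrahedron in disjoint circles. Spanning these by disjoint discs extends the neighbourhood to a region of $\Mt$, called a \emph{thickening} of $A$. The extension is unique up to isotopy fixing $K$. If $A\subset A'$, then every thickening of $A'$ contains a thickening of $A$.

\subsection{Balanced position}
Give each edge $e$ an arclength coordinate $x\in[-\frac12,\frac12]$. For $z\notin e$ in a face $F\supset e$, let $c(x,z)$ be the cosine of the angle between $[x,z]$ and the positive direction of $e$. It is strictly decreasing in $x$. It increases strictly as $z$ runs along the other two edges of $F$ from the negative to the positive end of $e$, provided $x$ is interior to $e$.

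Let $d$ be the greatest number of faces at an edge, and put $\kappa=100d$. A node $x$ whose arcs point towards points $z_F$, one in each face $F\supset e$, is \emph{balanced} if
\begin{equation}\label{eq:balance}
\sum_F c(x,z_F)=\kappa x .
\end{equation}
This says that $x$ is critical for the total length of the arcs plus $\frac\kappa2x^2$. Given $z=(z_F)$, there is a unique solution $x=b(z)$. It is \emph{central}, meaning that $|x|\le\frac1{100}$. If $x$ is central and $z,z'$ are central points of one other edge of $F$, then
\begin{equation}\label{eq:lip}
|c(x,z)-c(x,z')|\le3|z-z'|.
\end{equation}
So $b$ is strictly monotone in each $z_F$, and on central points it is a contraction for the supremum norm. A straight surface is balanced if all of its nodes are.

\subsection{Constants}\label{sub:constants}
Let $n$ be the total number of vertices and faces of $M$. Given at most $n$ vertices and faces of $K$, take the tetrahedra containing them, together with all tetrahedra touching these. Connected subsets of such a union have uniformly bounded diameter. Since $\Mt\cong\R^3$ and $G$ acts cocompactly, we may fix an integer $a\ge1$ so that each such subset lies inside a ball whose boundary has size at most $a$. Put $L=a+2$.

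\begin{lem}\label{lem:balanced}
There is $\eta>0$ such that the following hold for every normal region $R$.
\begin{enumerate}
\item[(i)] There is a unique way to move the nodes of $\partial R$ along their edges so that all are balanced. It weakly preserves their order on each edge.
\item[(ii)] In this position, the intervals of a slab that is not complete have positive length. If the slab also has fewer than $L$ intervals, they have length at least $\eta$.
\item[(iii)] Let $R$ be in this position, and let $S$ be a balanced disc or normal surface. Assign to each node of $S$ an interval of $R$ on the same edge. Suppose that, for each arc of $S$, a single piece of $R$ contains its ends and the intervals assigned to its nodes. Then each node lies in its assigned interval, and the trace of $S$ lies in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), start with all nodes at midpoints and iterate the monotone contraction $b$.

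For (ii), an interval containing a vertex has length more than $\frac25$. Any other interval is $[b(z),b(z')]$ with $z_F\le z'_F$ for all $F$. Its length is at least a fixed multiple of the distance from $z_F$ to $z'_F$, for each $F$. Across a strip, this distance is the length of the next interval. In a piece with three intervals it exceeds $\frac25$. Now follow a shortest chain of strips to such a piece.

For (iii), let $m$ be the supremum of the distances from the nodes to their intervals. Suppose that a node $y$ lies above the upper endpoint $s$ of its interval. In a given face, let the arcs from $y$ and $s$ lead to $z$ and $s'$. The piece lies below the line through $s$ and $s'$, so \eqref{eq:lip} gives $c(y,z)\le c(s,z)\le c(s,s')+3m$. By \eqref{eq:balance}, $\kappa(y-s)\le3dm$. The same holds at lower endpoints. Hence $\kappa m\le3dm$, and $m=0$.
\end{proof}

In particular, if neither $R$ nor its complement has a complete slab, then $\partial R$ remains embedded in balanced position.

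\section{A calculus of moves}\label{sec:moves}

\subsection{Shortcuts}
Let $S$ be the boundary of a normal region, and assume that $S$ has no closed component. A disc $D$ with $D\cap S=\partial D$ is \emph{bad} if $\partial D$ does not bound a disc in $S$ of weight at most $w(D)$.

\begin{lem}\label{lem:push}
Let $E$ be a disc transverse to $S$, with $\partial E$ contained in $S$ (respectively, disjoint from $S$). For a curve $\gamma\subset E\cap S$, let $E_\gamma\subset E$ be the disc it bounds. Suppose that no such $\gamma$ bounds a bad disc of weight at most $w(E_\gamma)$. Then $\partial E$ bounds a disc of weight at most $w(E)$ that is contained in $S$ (respectively, disjoint from $S$).
\end{lem}

\begin{proof}
Induct on the number of interior curves; if there are none, the claim is immediate. By induction, each interior curve $\gamma$ bounds a disc $S_\gamma\subset S$ with $w(S_\gamma)\le w(E_\gamma)$. If one of these contains $\partial E$, we are done. Otherwise choose $S_\gamma$ innermost, replace $E_\gamma$ by $S_\gamma$, and push it off $S$. This removes a curve, does not increase the weight, and preserves the hypothesis.
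\end{proof}

\begin{definition}\label{def:shortcut}
Let $X$ be a normal region whose boundary has no closed component. A \emph{shortcut} for $X$ is a balanced disc $D$ with $D\cap X=\partial D$, with non-empty trace and size at most $a$, which meets each tetrahedron in discs and satisfies:
\begin{itemize}
\item[(S1)] every subdisc of $D$ has least weight among the discs in $\Mt$ with its boundary;
\item[(S2)] if $\hat D$ is a disc with $\hat D\cap X=\partial\hat D=\partial D$ and $w(\hat D)=w(D)$, then every arc of $\hat D$ joins two distinct, non-adjacent sides of a piece of the complement of $X$.
\end{itemize}
In (S1), subdiscs are taken in the interior of $D$. The \emph{rim} of $D$ is the part of $X\cap K$ lying in the tetrahedra that meet $D$.
\end{definition}

Because $D$ meets the tetrahedra in discs, every component of its trace contains an end. The same is then true of its subdiscs.

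\begin{prop}\label{prop:shortcut}
Suppose that $S$ is balanced and admits a bad disc of size at most $a$. Then there is a shortcut whose rim and boundary lie strictly on one side of $S$, and whose trace has a point strictly on the other side.
\end{prop}

\begin{proof}
Let $k$ be the least size of a bad disc, on either side of $S$. Fix a free homotopy class in the complement of the one-skeleton that contains the boundary of a bad disc of size $k$. A \emph{competitor} is a bad disc of size $k$ with boundary in this class.

The usual disc swaps make a competitor meet faces in arcs and tetrahedra in discs. They cannot lower its size, so they change neither its weight nor its arcs. If its boundary enters and leaves a tetrahedron through the same face, an isotopy removes two ends. Every weight of a competitor is therefore attained by one whose boundary follows the reduced loop of the dual graph in the chosen class. This loop is non-trivial, since a curve inside one normal disc cannot bound a bad disc. As all nodes are within $k$ arcs of an end, only finitely many weights occur. Choose a competitor $D$ of least weight and, subject to that, with fewest ends.

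\emph{Condition (S2).} Let $X$ be the side of $S$ not containing $D$. A disc $\hat D$ as in (S2) is another competitor with the same weight and number of ends, and we may assume that it meets faces in arcs. We exclude three kinds of arc in turn, taking an outermost one each time.

Boundary-compressing along an arc with both ends on one wall gives two discs whose weights sum to $w(\hat D)$. If neither were bad, $\hat D$ would not be bad. So one is bad and the other has size zero. The first is then a competitor of the same weight with fewer ends, which is impossible. An arc with both nodes on one interval can be pushed across the edge, giving a bad disc of size $k-2$. Finally, an arc from a wall to an adjacent interval, on an edge $e$, can be pushed across the corner between them. This subtracts $e$ from $w(\hat D)$. It changes the weight of the disc bounded in $S$, if there is one, by $\pm e$. The result is a bad disc of size $k-1$. This proves (S2).

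\emph{Condition (S1).} Suppose that $E\subset D$ is a subdisc, and that $E'$ is a lighter disc with the same boundary. Suppose that a curve $\gamma\subset E'\cap S$ bounds a bad disc of weight at most $w(E'_\gamma)$. Then $|E'_\gamma|=|E'|=|E|=|D|=k$, so $\gamma$ is homotopic to $\partial D$ off the one-skeleton. That bad disc is a competitor lighter than $D$, which is impossible. By Lemma \ref{lem:push} we may therefore take $E'$ disjoint from $S$. Now repeat the proof of that lemma with $D$ in place of $S$, working on this side of $S$. No disc meeting $D$ only in its boundary is lighter than the subdisc it cuts off, by the choice of $D$. Hence $w(E)\le w(E')$, a contradiction.

\emph{Position.} Fix the ends of $D$ and straighten its arcs. Minimize the total length plus $\frac\kappa2\sum x^2$ over all positions of the nodes that weakly preserve their order, among themselves and relative to the nodes of $S$. Put $f(y)=\sum_Fc(y,z_F)-\kappa y$. At a vertex of $K$ the force $f$ points into the edge, so no node lies there.

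Consider a maximal set of coincident nodes, possibly including one of $S$. Their arcs do not cross, so $f$ is weakly increasing along the set. It is non-negative on the lowest node and non-positive on the highest, by minimality or because $S$ is balanced. So all of these nodes are balanced, and their arcs coincide in every face. If the set had two members, the coincidence would spread along the trace of $D$ to an end. This is impossible, since ends are distinct and, by (S2), no arc at an end runs along its wall. Thus $D$ is balanced and embedded, and meets $S$ only in $\partial D$.

These conditions persist if the ends move slightly and the nodes are rebalanced. Shrinking $X$ by a small normal isotopy gives the required shortcut.
\end{proof}

\subsection{Moves and sweeps}
A \emph{move} is a pair of compact polyhedra in $K$, its \emph{rim} and its \emph{output}, of one of five types.
\begin{itemize}
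\item[(M1)] \emph{Convex hull.} The rim is a polygonal path in a face, and the output is its convex hull.
\item[(M2)] \emph{Star.} Take a point $x_0$ of an edge $e$ and an interior point $z_F$ of each face $F\supset e$, and put $x=b(z)$. The rim is $\bigcup_F[x_0,z_F]$. The output is the union of the triangles $x_0xz_F$.
\item[(M3)] \emph{Shortcut.} The rim is the rim of a shortcut $D$. The output is its union with the trace of $D$.
\item[(M4)] \emph{Band.} Take non-degenerate segments $I_0,\dots,I_r$ in edges, with consecutive ones in different edges of a common face, such that some $L$ of them have pairwise disjoint interiors. The output is the union of the quadrilaterals $\conv(I_{j-1}\cup I_j)$. The rim consists of the two sides of each quadrilateral that join $I_{j-1}$ to $I_j$.
\item[(M5)] \emph{Filling.} The output is a non-empty compact polyhedron in $K$, and the rim is its frontier in $K$.
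\end{itemize}
In each case the output contains the rim, and each of its components meets the rim.

The \emph{star disc} of a move (M2) is the disc transverse to $e$ with trace $\bigcup_F[x,z_F]$. It is balanced. It also satisfies (S1): two discs with the same boundary together meet the boundary of each face an even number of times, and $e$ lies in at least three faces.

\begin{definition}\label{def:sweep}
A \emph{sweep} is an equivariant family of moves, indexed by a non-empty totally ordered set on which $G$ acts freely, preserving the order and with finitely many orbits, such that the rim of each move lies in the union of the outputs of earlier moves.
\end{definition}

\subsection{A maximum principle}

\begin{prop}\label{prop:barrier}
Consider a move with output $C$.
\begin{enumerate}
\item[(i)] Let $P$ be a polygonal path in a face. If $P$ misses $C$ and $\conv P$ misses the rim, then $\conv P$ misses $C$.
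\item[(ii)] Let $E$ be a shortcut, a star disc, or a subdisc of one of these. If $\partial E$ lies outside a thickening of $C$ and the trace of $E$ misses the rim, then the trace of $E$ misses $C$.
\end{enumerate}
\end{prop}

\begin{proof}
A line that meets $\conv P$ meets $P$. This gives:
\begin{itemize}
\item[($*$)] Suppose that a segment in the face meets $\conv P$, and that each of its endpoints lies outside $\conv P$ or on an edge not containing the segment. Then the segment meets $P$.
\end{itemize}

Part (i) is clear for (M5). For the other moves, the part of $C$ in the face is the union of the rim and of convex sets whose corners are rim points or nodes. From each node a segment of $C$ runs across the face to a rim point or to another edge. By ($*$), $\conv P$ misses these segments, hence all the corners, and hence all the sides of the convex sets. So it misses $C$.

For (ii), note that no end of $E$ lies in $C$. Type (M1) follows from ($*$). Type (M5) follows because each component of the trace contains an end. If the trace meets a band without meeting its rim, it runs the whole length of the band, so $|E|\ge L>a$, which is false.

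For (M2), say $x_0<x$. If the trace meets a triangle, then $E$ has a node $y\in(x_0,x]$. In each face, the arc from $y$ crosses $[x,z_F]$, or else $y=x$ and it leaves strictly above $[x,z_F]$. Its cosine therefore exceeds $c(x,z_F)$. Then \eqref{eq:balance} gives $y>x$, a contradiction.

It remains to treat a shortcut $D$ for a region $X$. Suppose that the traces of $D$ and $E$ meet.

\emph{General position.} No end of either disc lies on the other. So either two arcs cross inside a face, or there is a common node at which the arcs do not all coincide. In the second case, \eqref{eq:balance} shows that $E$ leaves the node above $D$ in one face and below $D$ in another. Slide all ends of $D$ along their walls towards one side of $D$, and rebalance. This moves every node and arc, and preserves (S1) and (S2). After a generic small slide, the traces have no common node and cross transversally at least once.

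The disc $D$ and the surface $\partial X$ cut each tetrahedron meeting $D$ into balls. After an isotopy fixing $K$, the given thickening therefore contains $D$ and the part of $X$ in these tetrahedra. Circles of intersection inside a tetrahedron can be removed by an isotopy of $E$. So we may assume that $E$ misses this part of $X$, and meets $D$ in a non-empty collection of closed curves, each crossing $K$.

\emph{Exchange.} Take a curve that is innermost on $E$, bounding $E_1\subset E$ and $D_1\subset D$. By (S1) for both discs, $w(E_1)=w(D_1)$. Each component of the intersection of $E_1$ with a tetrahedron contains a node or meets $\partial E_1$. Hence $E_1$ lies in tetrahedra meeting $D$, and misses $X$. So (S2) applies to $\hat D=(D\smallsetminus D_1)\cup E_1$.

Push $\hat D$ slightly off $D$, and let $W$ be the region between them. It is the ball bounded by $D_1\cup E_1$ together with a thin collar on $D\smallsetminus D_1$. This ball misses $\partial X$, whose components are unbounded. It contains no vertex, since its boundary meets every edge an even number of times.

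The region $W$ meets edges and walls in segments. Call a segment \emph{mixed} if it joins $D$ to $\hat D$. Segments on walls are mixed. Since $w(D)=w(\hat D)$, each edge carries as many segments from $D$ to $D$ as from $\hat D$ to $\hat D$. In particular it carries an even number of unmixed segments.

A closed curve of $\hat D$ in a face must run alongside an arc of $D$, since $E_1$ is straight. Thus every component of $W$ in a face $F$ has an arc of $D$ on its boundary. It contains no corner of the quadrilateral or hexagon in which it lies. By (S2), its outer boundary consists either of two arcs and two segments, or of three arcs and three segments on alternate sides of a hexagon. In the second case the number of unmixed segments is odd. So the three segments do not lie on walls, and hence lie on the three edges. There is at most one such component in $F$, and the other components contribute an even number of unmixed segments. This contradicts the parity count.

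So every component has exactly two arcs, and being mixed propagates along the trace of $D$. Each node of $D$ is joined to an end, so no segment joins $D$ to $D$. Therefore all segments are mixed, and each component has one arc from each disc.

\emph{Contradiction.} An arc of $E_1$ can now reach $\partial E_1$ only on the one arc of $D$ in its component. Both are straight, so this happens at most once. Hence $E_1$ has a node. Choose a node $\hat y$ of $E_1$ whose segment $[y,\hat y]$ in $W$ has the greatest length $m>0$, and orient the edge so that $y<\hat y$. In each face, the arcs from $y$ and $\hat y$ either meet or run to another such segment. By \eqref{eq:lip}, the cosine at $\hat y$ exceeds that at $y$ by at most $3m$. So $\kappa m\le3dm$, which is false.
\end{proof}

\section{Sweeps and foliations}\label{sec:foliation}

This section proves Theorem \ref{thm:foliation}. Fix a sweep.

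\subsection{The regions of a sweep}
For an initial segment $I$ of the sweep, let $A_I$ be the union of its outputs. Only finitely many outputs meet a given compact set, so there is an earliest one if there are any. Considering this earliest move, whose rim must miss the set, gives three facts. The last two use Proposition \ref{prop:barrier}.
\begin{enumerate}
\item[(a)] Every component of $A_I$ is unbounded.
\item[(b)] For each face $F$, the components of $F\smallsetminus A_I$ are convex.
\item[(c)] If $E$ is as in Proposition \ref{prop:barrier}(ii) and $\partial E$ lies outside a thickening of $A_I$, then the trace of $E$ misses $A_I$.
\end{enumerate}
Add to $A_I$ the components of each $F\smallsetminus A_I$ that miss $\partial F$, thicken, and then add all bounded complementary components. Call the result $N_I$. The surface $\partial N_I$ has no closed component and contains no closed curve in a face. Hence each of its components meets an edge.

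Use derived neighbourhoods in an invariant subdivision of $K$ in which all outputs and traces of star discs are subcomplexes. Let $U$ be the trace of a bounded component added in forming $N_I$, and let $g\ne1$. Replacing $g$ by $g^{-1}$ if necessary, $gI\supset I$. If $gU$ met $U$ it would lie in $U$, which is impossible. So $U$ is disjoint from its translates, and has uniformly bounded diameter. Thus each tetrahedron is affected by only finitely many moves, and each move affects only finitely many tetrahedra. Choosing the spanning discs in one tetrahedron of each orbit, we make the $N_I$ nested and equivariant, with each move causing a compactly supported change.

\subsection{The effect of a move}
For a compactly supported change in a region $N$, put
\[\Delta=\text{(change in }|\partial N|\text{)}-(a+1)\,\text{(change in }\chi(\partial N)\text{)}.\]
A \emph{push} is the attachment of a ball to $N$ along a disc.

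\begin{lem}\label{lem:step}
The change in $N_I$ caused by one move is a finite sequence of operations, each of which either has $\Delta<0$ or is a push that preserves size.
\end{lem}

\begin{proof}
We use two basic operations.

The first attaches a neighbourhood of a disc $E$ properly embedded in the complement, and then fills any bounded complementary component. Here $E$ is to have size at most $a$, and least size among discs with its boundary. If $\partial E$ bounds a disc in $\partial N$, this is a push with $\Delta\le0$. Otherwise no sphere is cut off, so $\chi$ increases by at least $2$. The size increases by at most $2a$, so $\Delta<0$.

The second applies when a complementary component in a face is a half-disc meeting the edges in a single interval. Pushing across it removes that interval, and has $\Delta=-2$.

In what follows, the complement continues to meet each tetrahedron in balls. Once the output has been added, attaching discs of size zero in faces and tetrahedra therefore brings the region to the form $N_I$. We go through the five types.

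(M1) Let $Q$ be the convex hull. The rim is connected and contains the corners of $Q$. By (b), each component of $Q\smallsetminus A_I$ therefore meets $\partial Q$ in at most one segment. Adding it is a disc attachment of size zero, a push that crosses no edge, or the second operation.

(M3) Isotope the shortcut $D$, fixing $K$, so that $\partial D\subset N_I$ and every curve of $D\cap\partial N_I$ crosses $K$. We claim that the components of $D\smallsetminus N_I$ are discs. Otherwise some subdisc $E$ has boundary outside $N_I$ and trace meeting $N_I$. By (c) its trace misses $A_I$, and hence the derived neighbourhood of $A_I$. Each component of the trace reaches $\partial E$, so the trace misses the parts filled in as well. This proves the claim. By (S1), the first operation attaches these discs one at a time.

(M2) Attach the star disc in the same way. Property (b) persists, so the triangles can then be added as in (M1).

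(M4) By (b), each complementary component in a quadrilateral meets each of its two edges in at most one interval. Remove as many intervals of the band as possible by the second operation. Any that remains lies in a chain running the length of the band, which contains at least $L$ distinct intervals. Attach a tube along one of them, and remove the rest of the chain by the second operation. Taken together this has $\Delta\le-2L+2(a+1)<0$. Repeat until no interval remains.

(M5) The output already lies in $N_I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:foliation}}
Let $N_\infty$ be the region of the whole sweep, and let $\Sigma=\partial N_\infty/G$. This is a closed surface with no sphere components. Size and Euler characteristic are sums of contributions from edges, faces and tetrahedra. At a fixed simplex, the changes due to all moves add up to the contribution of $\partial N_\infty$. By equivariance, the sum of $\Delta$ over one move from each orbit is
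\[|\Sigma|-(a+1)\chi(\Sigma)\ \ge\ |\Sigma|\ \ge\ 0.\]
By Lemma \ref{lem:step}, every operation is a push that preserves size, and $|\Sigma|=0$. Hence $\Sigma$ is empty and $N_\infty=\Mt$.

We obtain an invariant tiling of $\Mt$ by balls, with an invariant total order. Each tile meets the union of the earlier ones in a disc, its bottom. The rest of its boundary is a disc of the same size, its top. Smoothing the tiles so that top and bottom meet in a cusp makes the union of their boundaries a cooriented branched surface $B$. The complement of a fibred neighbourhood of $B$ has one component $D^2\times[0,1]$ for each tile.

The tiles form a countable ordered $G$-set. Its dynamical realization is an action of $G$ on $\R$ by increasing homeomorphisms, with an equivariant, strictly increasing map $t$ from tiles to $\R$. Each fibre of the neighbourhood runs from a tile $T$ to a later tile $T'$. Parametrize it by $[t(T),t(T')]$, giving any vertical boundary segment in it the constant value of the adjacent tile. This can be done continuously and equivariantly, cell by cell over $B$, because $G$ acts freely and the increasing parametrizations of an interval form a contractible space. Collapse each $D^2\times[0,1]$ to a disc. The level sets then form an invariant cooriented foliation, which descends to $M$.

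Suppose that it has a compact leaf $\Lambda$. No level set has a closed component, so a lift of $\Lambda$ has non-trivial stabilizer, and this fixes its level. As $G$ acts freely on the moves, that level neither belongs to a tile nor separates two tiles of one move. So the lift is parallel to a component of some $\partial N_I$, and the cycle in $B/G$ carrying $\Lambda$ has positive size. Since $H_2(M;\Z)=0$, this cycle is an integer combination of boundaries of tiles. Size extends linearly to chains of cooriented sectors, and it vanishes on the boundary of each tile. This is a contradiction. \qed

\section{An alternative for ordered actions}\label{sec:alternative}

In this section $G$ is an arbitrary group. Let $V$ be a free $G$-set with finitely many orbits. A \emph{rule} is a pair $(S,v)$, where $v\in V$ and $S\subset V$ is finite and non-empty.

\begin{prop}\label{prop:alternative}
Let $\cR$ be an invariant set of rules. Let $\Omega$ be a non-empty, densely ordered set on which $G$ acts freely, preserving the order. Then at least one of the following holds.
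\begin{enumerate}
\item[(i)] There are a non-empty invariant set $V'\subset V$ and an equivariant map $f\colon V'\to\Omega$ such that each $v\in V'$ has a rule $(S,v)\in\cR$ with $S\subset V'$ and $\max f(S)<f(v)$.
\item[(ii)] There is an invariant total preorder on $V$, whose classes have trivial stabilizers, such that $v\le\max S$ for every $(S,v)\in\cR$.
\end{enumerate}
\end{prop}

\begin{proof}
We induct on the number of orbits, for all groups and all $\Omega$ at once. There is nothing to prove if $V$ is empty. Assume that (i) fails.

Fix an equivariant map $f_0\colon V\to\Omega$. Let $\cF$ be the set of equivariant maps $f\le f_0$ such that each $v$ with $f(v)<f_0(v)$ has a rule $(S,v)\in\cR$ with $\max f(S)<f(v)$. It contains $f_0$ and is closed under pointwise minima. Let $u=\inf\cF$, with values in the Dedekind completion of $\Omega$ together with $-\infty$.

Every rule in $\cR$ satisfies
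\begin{equation}\label{eq:closed}
u(v)\le\max u(S).
\end{equation}
Otherwise there are $f\in\cF$ and $x\in\Omega$ with $\max f(S)<x<u(v)$. Lowering $f(gv)$ to $gx$ for all $g$ gives a member of $\cF$ below $u$ at $v$, which is absurd. Moreover, $u=f_0$ on at least one orbit. Otherwise some $f\in\cF$ would be below $f_0$ everywhere, giving (i).

Let $t$ be a value of $u$ with non-trivial stabilizer $H$, so that $t\notin\Omega$. The set $V_t=u^{-1}(t)$ is a free $H$-set. Its orbits inject into those of $V$ and miss the orbit just found. Give it the rules $(S\cap V_t,v)$, for those $(S,v)\in\cR$ with $v\in V_t$ and $\max u(S)\le t$. The sets $S\cap V_t$ are non-empty by \eqref{eq:closed}. We claim that (ii) holds for $V_t$. By induction it suffices to find an ordered $H$-set for which (i) fails.

If $t=-\infty$, take $\Omega$ itself, since (i) for $V_t$ would give (i) for $V$. Otherwise, form the ultrapower of $\Omega_{<t}$ along an ultrafilter on $\Omega_{<t}$ containing all non-empty final segments. Let $\Omega'$ consist of its elements greater than every element of $\Omega_{<t}$. This set is non-empty and densely ordered, and $H$ acts on it freely.

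Suppose that (i) holds for $V_t$ and $\Omega'$, on a set $V'$ with orbit representatives $v_i$ and rules $(S_i\cap V_t,v_i)$. Choose $f_1\in\cF$ and $x\in\Omega_{<t}$ with $f_1<x$ on the finite set $\bigcup_iS_i\smallsetminus V_t$. Condition (i) is a finite system of strict inequalities between $H$-translates of the values at the $v_i$. Since it has a solution in $\Omega'$, it has a solution $f_2$ in $\Omega_{<t}$ with every $f_2(v_i)>x$. Extend $f_2$ equivariantly over $GV'$. The map equal to $f_2$ on $GV'$ and to $f_1$ elsewhere lies in $\cF$, and is below $u$ on $V'$. This contradiction proves the claim.

Now preorder $V$ by $u$. Refine this on each such $V_t$ by the preorder from the claim, chosen for one $t$ in each orbit and transported by $G$. By \eqref{eq:closed}, the result satisfies (ii).
\end{proof}

\section{Constructing a sweep}\label{sec:construct}

This section proves Theorem \ref{thm:existence}.

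\subsection{Hulls}
The \emph{hull} of a collection of compact polyhedra in $K$ is the smallest collection that contains it, is closed under finite unions and subpolyhedra, and contains the output of a move whenever it contains the rim. Its elements are called \emph{derivable}. Each is obtained from finitely many generators by finitely many moves.

\begin{lem}\label{lem:derive}
Suppose given a non-empty equivariant family of non-empty compact polyhedra in $K$, indexed by a $G$-set with finitely many orbits. Suppose that it has an invariant total preorder whose classes have trivial stabilizers, and that each member is derivable from strictly earlier members. Then there is a sweep.
\end{lem}

\begin{proof}
Refine the preorder to an invariant total order by numbering the orbits. Choose derivations equivariantly. Order their moves first by the member being derived, and then by position in the derivation. Each point of a member lies in an earliest member, and hence in the output of a move in the derivation of that earliest member. So the family of moves is non-empty, and every rim is covered by earlier outputs.
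\end{proof}

In our hulls, each derivable vertex will have a derivable neighbourhood in $K$. This will hold for the generators, and the moves preserve it.

Two derivable points of an edge or a face are equivalent if the segment between them is derivable. By (M1) this is an equivalence relation. Its classes are convex, and we call them the \emph{intervals} and \emph{pieces} of the hull. A hull \emph{carries} a normal region $R$ if each interval of $R$ can be assigned an interval of the hull on the same edge, so that intervals in a common piece go to a common piece, and an interval containing a vertex goes to one containing that vertex.

\begin{lem}\label{lem:carry}
If a hull carries a normal region $R$ in balanced position, then every compact polyhedron in $R^\circ$ is derivable, and lies in the assigned pieces.
\end{lem}

\begin{proof}
For each node $s$ of $\partial R$, choose a point $x_s$ in the assigned interval. After one star move, $x_s$ is central. Now make a star move at $x_s$, taking each $z_F$ on $[x_s,x_{s'}]$ and close to $x_{s'}$, where $s'$ is the neighbour of $s$ in $F$. This performs one step of the contraction of Lemma \ref{lem:balanced}(i), with arbitrarily small error. Repeating, we find points of the assigned intervals arbitrarily close to the nodes. The claim follows by (M1).
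\end{proof}

Let $\cC$ be a set of intervals of a hull $Y$ that includes all those containing a vertex. Define slabs in $\cC$ as before, a strip now being a piece with exactly two members of $\cC$ and no vertex. Call $\cC$ \emph{admissible} if no piece contains exactly one member, and every slab has fewer than $L$ members.

\begin{lem}\label{lem:core}
There is a largest admissible set. It is the set of intervals of a balanced normal region $X(Y)$ carried by $Y$, whose intervals have length at least $\eta$. The complement of $X(Y)$ has no complete slab and no bounded component. Moreover:
\begin{enumerate}
\item[(i)] if $Y\subset Y'$, then $X(Y)\subset X(Y')$, compatibly with the inclusion of intervals of $Y$ in those of $Y'$;
\item[(ii)] a shortcut with rim in $X(Y)^\circ$ has its trace in $X(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cC$ be admissible and $\cC\subset\cC'$. A slab of $\cC'$ that meets $\cC$ is contained in a slab of $\cC$, since a strip containing one member of $\cC$ contains two. Hence the union of all admissible sets is admissible.

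It has no complete slab. Indeed, joining one point from each member of such a slab gives the trace of a closed normal surface, and the part of $K$ inside it is derivable by (M5). Distinct nodes lie in distinct intervals of $Y$, so each of these intervals reaches a vertex, a contradiction. Thus every member is within $L$ strips of one that contains a vertex or lies in a piece with three members. There is at most one such piece in each face, so the set is locally finite. It therefore defines a normal region.

A complementary slab with at least $L$ intervals gives a band that merges two distinct members. A bounded complementary component gives a filling that merges two members or derives a further vertex. Both are impossible. Lemma \ref{lem:balanced} now provides the balanced position and the bound $\eta$.

For (i), take the intervals of $Y'$ that contain a member or a vertex. Strips in this set lift to strips for $Y$, so the set is admissible. Apply Lemma \ref{lem:balanced}(iii).

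For (ii), the rim is derivable by Lemma \ref{lem:carry}, and hence so is the trace. Add to the largest admissible set the intervals of $Y$ containing the nodes of the shortcut. Each arc from a node leads to another edge or to a piece with two members, so no piece has exactly one member. A slab either lies in an old slab or has at most $a<L$ members. So the enlarged set is admissible, and nothing was added. Apply Lemma \ref{lem:balanced}(iii) again.
\end{proof}

\subsection{Probes}
Mark equally spaced \emph{net points} on each edge, from $-\frac38$ to $\frac38$, with spacing less than $\eta/2$. There are two kinds of \emph{probe}. The first is a segment, possibly degenerate, between two net points of a face; it is a \emph{chord} if they lie on different edges. The second is the union $U_v$ of the corner triangles of side $\frac18$ at a vertex $v$.

Apply Proposition \ref{prop:alternative} to the set of probes, with $\Omega=G\times\Q$ ordered lexicographically. The rules are the pairs $(S,p)$ with $p$ derivable from $S$. In case (i), Lemma \ref{lem:derive} gives a sweep. So \emph{assume that case (ii) holds}, and call the classes of the preorder \emph{levels}.

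Let $\tau$ denote a downward closed set of probes, and let $Y_\tau$ be its hull. A probe lies in $Y_\tau$ if and only if it lies in $\tau$. Put
\[X_\tau=X(Y_\tau),\qquad O_\tau=K\smallsetminus X_\tau .\]
By Lemmas \ref{lem:carry} and \ref{lem:core}, each member of the largest admissible set contains a net point, and $U_v\in\tau$ if and only if $v\in X_\tau$.

The \emph{atoms} of an edge are the segments between consecutive net points and the probes $U_v$ at its two ends. An atom is \emph{free} for $\tau$ if it is not in $\tau$. The position of a free atom $\sigma$ among the net points of the members determines an interval $J_\tau(\sigma)$ of $O_\tau$, and every interval of $O_\tau$ arises in this way. By Lemma \ref{lem:core}(i), $J_\tau(\sigma)$ shrinks as $\tau$ grows. Let $J(\sigma)$ be its smallest value, attained when $\tau$ consists of all probes strictly below $\sigma$.

For two atoms $\sigma,\sigma'$ of an edge, the intervals $J(\sigma)$ and $J(\sigma')$ are nested or occur in the same order as the atoms. To see this, compare them at the lower of the two levels. We can therefore choose points $\phi(\sigma)\in J(\sigma)$, equivariantly and weakly increasing along each edge, with $\phi(U_v)=v$.

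For a face $F$ and atoms $\sigma,\sigma'$ of its edges, possibly equal, define a \emph{dual probe}. It is the segment $[\phi(\sigma),\phi(\sigma')]$, together with $U_v$ if this is one of the two atoms. It is \emph{blocked} by $\tau$ if $\tau$ contains $\sigma$, or $\sigma'$, or a chord of $F$ separating them. The \emph{level} of the dual probe is the least level of these finitely many probes. Let $Z_\tau$ be the hull of the dual probes not blocked by $\tau$.

\begin{lem}\label{lem:dual}
The dual probes not blocked by $\tau$ lie in $O_\tau$, and every compact polyhedron in $O_\tau$ lies in $Z_\tau$.
\end{lem}

\begin{proof}
If $J_\tau(\sigma)$ and $J_\tau(\sigma')$ lie in different pieces of $O_\tau$, then a piece of $X_\tau$ separates them. A chord joining two of its members then lies in $\tau$ and separates $\sigma$ from $\sigma'$. This proves the first claim.

Let $J$ be an interval of $Y_\tau$ containing a net point but no vertex. The atoms $J^-$ and $J^+$ just before and after its net points are free. Let $\cC$ consist of the intervals containing a vertex, and of those $J$ for which $\phi(J^-)$ and $\phi(J^+)$ lie in different intervals of $Z_\tau$. We claim:
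\begin{itemize}
\item[($\dagger$)] Two free atoms of a face have images in the same piece of $Z_\tau$, unless they are separated by a chord in $\tau$ joining two members of $\cC$.
\end{itemize}
The pieces of $Y_\tau$ containing chords are disjoint convex sets, which divide the face into regions. Free atoms in one region give a dual probe that is not blocked. To pass from one of the given atoms to the other, we cross these pieces one at a time. By hypothesis we can go around each of them, in one direction or the other, meeting only intervals $J\notin\cC$. For these, $\phi(J^-)$ and $\phi(J^+)$ are joined in $Z_\tau$. This proves ($\dagger$).

Applying ($\dagger$) to $J^-$ and $J^+$ shows that no piece contains exactly one member of $\cC$. Suppose that a slab of $\cC$ has at least $L$ members. The segments $[\phi(J^-),\phi(J^+)]$ for its members have disjoint interiors, since $\phi$ is monotone. By ($\dagger$), a walk through $L$ of them gives a band with rim in $Z_\tau$. Its output contradicts the definition of $\cC$.

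So $\cC$ is admissible, and lies in the largest admissible set. Now ($\dagger$) shows that $Z_\tau$ carries the region complementary to $X_\tau$. Apply Lemma \ref{lem:carry}.
\end{proof}

\subsection{The regions determined by the dual probes}

\begin{lem}\label{lem:Z}
The intervals and pieces of $Z_\tau$ are those of a balanced normal region $R_\tau$, whose boundary has no closed component and whose complementary intervals have length at least $\eta$. Every compact polyhedron in $R_\tau^\circ$ lies in $Z_\tau$, and every element of $Z_\tau$ is contained in $R_\tau$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:dual} and induction on derivations, every piece of $Z_\tau$ meets at least two edges, and every derivable point is joined to $O_\tau$ by a derivable path. The components of $O_\tau$ are unbounded, and each contains a vertex or a piece with three intervals.

A \emph{gap} on an edge is a division of the intervals of $Z_\tau$ on it into non-empty lower and upper parts. In an adjacent face, a gap \emph{continues} to a gap on a second edge if pieces on both sides of it meet that edge. For each edge and face, at most one gap fails to continue.

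Suppose that $L$ distinct gaps are connected by continuation, and take a walk through them. Fix a point in each interval. Choose intervals on the two sides of the first gap, and follow their pieces along the walk. Distinct gaps on an edge are separated by an interval. So if the initial intervals are close enough to the gap in the order, we obtain segments with disjoint interiors across the distinct gaps. The resulting band joins the two sides of a gap, which is absurd.

Nor can a finite set of gaps continue within itself in every face. It would define a closed normal surface enclosing some intervals of $Z_\tau$, and these could not be joined to $O_\tau$. Hence every gap is within $L$ steps of one that fails to continue, and each edge has finitely many gaps.

So the intervals and pieces define a normal region $R_\tau$. Its complementary slabs have fewer than $L$ intervals and are not complete. By the first paragraph, $R_\tau$ has no bounded component and no complete slab. By (M5), its complement has no bounded component. Put $R_\tau$ in balanced position, and apply Lemmas \ref{lem:balanced}(ii) and \ref{lem:carry}.

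Finally, each derivable point lies in the corresponding piece of $R_\tau$, by induction on derivations. For $O_\tau$ and for (M2) and (M3), use Lemma \ref{lem:balanced}(iii). For (M1) and (M4), use convexity. For (M5), use that the complementary components are unbounded.
\end{proof}

\begin{prop}\label{prop:least}
Let $E$ be a disc of size at most $a$, transverse to $\partial R_\tau$, with $\partial E\subset\partial R_\tau$. Then $\partial E$ bounds a disc in $\partial R_\tau$ of weight at most $w(E)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:push}, it suffices to exclude bad discs of size at most $a$. If there is one, take the shortcut $D$ given by Proposition \ref{prop:shortcut}.

If its rim lies in $R_\tau^\circ$, then its trace lies in $Z_\tau$, and so is contained in $R_\tau$. This is false. So its rim and boundary lie outside $R_\tau$. Since $R_\tau$ contains the closure of $O_\tau$, the rim lies in $X_\tau^\circ$. By Lemma \ref{lem:core}(ii) the trace misses $O_\tau$, and hence the generators of $Z_\tau$. Every element of $Z_\tau$ has a thickening that misses $\partial D$. By Proposition \ref{prop:barrier}(ii) and induction on derivations, the trace misses every element of $Z_\tau$. But it meets $R_\tau^\circ$, contradicting Lemma \ref{lem:Z}.
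\end{proof}

\subsection{Crossing a level}
Fix a level $\lambda$. Let $\tau$ consist of the probes of level at most $\lambda$, and $\tau'$ of those of level less than $\lambda$. Then $Z_\tau\subset Z_{\tau'}$, so $R_\tau\subset R_{\tau'}$.

\begin{prop}\label{prop:nochange}
$R_\tau=R_{\tau'}$.
\end{prop}

\begin{proof}
Write $R=R_\tau$ and $R'=R_{\tau'}$, with boundaries $S$ and $S'$. The regions of Lemma \ref{lem:Z} form a monotone, equivariant family. Consider whether a region contains a given vertex, contains a given net point, meets a given atom, or has a piece with three intervals in a given face. Each such condition changes at most once along the family. If the conditions for an object and for its $g$-translate both change at $\lambda$, then $g\lambda=\lambda$, so $g=1$. Hence only finitely many change between $R$ and $R'$, and at most $n$ of these concern vertices or faces.

Separate $S$ from $S'$ slightly where they touch. The tetrahedra cut the region between them into \emph{blocks}. A block is \emph{exceptional} if it is not the product between two parallel normal discs. Such a block contains a vertex, or meets a face in a piece with three intervals. So it lies in a tetrahedron containing one of the at most $n$ vertices and faces above.

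Any other block is \emph{mixed} if it joins $S$ to $S'$, and \emph{unmixed} otherwise. An interval of an unmixed block is of one of two kinds. It may be a complementary interval of $R$ contained in $R'$, and then it contains a net point. Or it may be an interval of $R'$ disjoint from $R$. Then it meets an atom that misses $R$, since the neighbouring complementary intervals of $R'$ have length at least $\eta$. In both cases one of the conditions changes. So there are finitely many unmixed blocks.

Let $T\subset S$ and $T'\subset S'$ be regular neighbourhoods of the normal discs facing exceptional or unmixed blocks. They are compact. The mixed blocks identify the rest of $S$ with the rest of $S'$, preserving weights. Each curve $\gamma\subset\partial T$ is joined to its partner $\gamma'\subset\partial T'$ by an annulus of size zero. Mixed and unmixed blocks share no interval, so these curves run alongside exceptional blocks.

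By Section \ref{sub:constants}, $\gamma$ lies inside a ball whose boundary has size at most $a$. By Proposition \ref{prop:least}, each curve in which $S$ meets that sphere bounds a disc of size at most $a$ in $S$. The component of $S$ in the ball that contains $\gamma$ lies in one of these discs, since otherwise $S$ would have a closed component. So $\gamma$ bounds a disc $S_\gamma\subset S$ of size at most $a$. Likewise $\gamma'$ bounds a disc $S'_\gamma\subset S'$ of size at most $a$. Adding the annulus and applying Proposition \ref{prop:least} in both directions gives
\[w(S_\gamma)=w(S'_\gamma).\]

Remove from $S$ the unbounded components of $S\smallsetminus T$. What remains is the disjoint union of the discs $S_\gamma$, for those $\gamma$ adjacent to an unbounded component. The same holds in $S'$, for the partner curves. Hence $S$ and $S'$ meet every edge the same number of times. Normal surfaces are determined by these numbers, and balanced position is unique, so $S=S'$. Since $R$ and $R'$ differ in only finitely many vertices, they are equal.
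\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We may assume case (ii) of Proposition \ref{prop:alternative}, as above. A dual probe of level $\lambda$ is not blocked by $\tau'$, so it lies in
\[O_{\tau'}\subset R_{\tau'}^\circ=R_\tau^\circ .\]
By Lemma \ref{lem:Z} it lies in $Z_\tau$. That is, it is derivable from dual probes of level greater than $\lambda$. Apply Lemma \ref{lem:derive} to the dual probes, with the order of levels reversed.
\end{proof}

\section{Taut foliations and L-spaces}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A closed, orientable, irreducible three-manifold with positive first Betti number has a coorientable taut foliation, by Gabai \cite{Gabai}. Otherwise $M$ is a rational homology sphere. Theorems \ref{thm:existence} and \ref{thm:foliation} give a coorientable foliation with no compact leaf. A non-compact leaf meets some foliation chart in two plaques, and hence meets a closed transversal. So the foliation is taut.
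\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L}]
Suppose that an L-space has left-orderable fundamental group. Its prime summands are irreducible, and are L-spaces by the K\"unneth formula. One of them has non-trivial, and so left-orderable, fundamental group. It has a coorientable foliation without compact leaves, as above, and the leaves may be taken to be smooth \cite{Calegari-smooth}. But an L-space has no coorientable taut foliation, by Ozsv\'ath and Szab\'o \cite{OS} and the extension of their theorem to continuous foliations with smooth leaves by Bowden \cite{Bowden} and Kazez and Roberts \cite{KR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:applications}]
Boyer, Gordon and Hu \cite{BGH} prove that the manifolds in (i) have left-orderable fundamental groups. Apply Theorem \ref{thm:main} and Corollary \ref{cor:L}. Irreducibility is automatic for cyclic branched covers of prime knots \cite{Plotnick}. For (ii), an integer homology sphere with a coorientable taut foliation has left-orderable fundamental group, by Boileau and Boyer \cite{BB}. The converse is Theorem \ref{thm:main}.
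\end{proof}

\end{document}
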